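\documentclass[11pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}

\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sph}{\mathbb S}
\newcommand{\calL}{\mathcal L}
\newcommand{\calT}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Special Hermite expansions]
{The Bochner--Riesz conjecture for special Hermite expansions fails in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let \(\calL\) be the twisted Laplacian on \(\C^d\). Its Bochner--Riesz means
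have been conjectured to converge in \(L^p\) in the range predicted for the
Laplacian on \(\R^{2d}\), and this is known for \(d=1\). We disprove the
conjecture for every \(d\ge2\). The counterexample applies to every nonzero
constant magnetic field in \(\R^n\), \(n\ge3\). We also prove that the
conjectured index for \(\calL\) is correct when \(p\ge2(3d+1)/(3d-1)\).
Assuming the restriction conjecture in \(\R^{2d+1}\), the counterexample
locates the exact threshold: for \(d\ge2\), the means of all positive orders
converge if and only if \(|1/2-1/p|\le1/(4d+2)\).
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
Let \(B\) be a real antisymmetric \(n\times n\) matrix, and let
\[
 \calL_B=\bigl(-i\nabla+\tfrac12Bz\bigr)^2
\]
be the Schr\"odinger operator on \(\R^n\) with constant magnetic field \(B\).
The main example is \(\R^n=\C^d\) with \(Bz=iz\). It gives the twisted
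Laplacian
\[
 \calL=-\Delta+\tfrac14|z|^2
 -i\sum_{j=1}^d(x_j\partial_{y_j}-y_j\partial_{x_j}),\qquad z=x+iy,
\]
which is a Hermite operator plus an angular momentum. Its eigenvalues are
\(2k+d\), \(k\ge0\), and we write \(\Pi_k\) for the spectral projections. The
series \(\sum_k\Pi_kf\) is the special Hermite expansion of \(f\)
\cite{Thangavelu}. For \(d=1\) its eigenfunctions are, after a dilation, the
polar Laguerre--Hermite functions that Xie--Zhang \cite{XieZhang} used to prove
the log-free endpoint bound for the planar Hermite projections.

The sharp \(L^2\to L^p\) bounds for the projections are now known both for the
Hermite operator \cite{KochTataru,JLR,XieZhang} and for \(\calL\)
\cite{KochRicci}. One of the main reasons for studying them is the summability
problem. Put
\[
 S_\lambda^\delta=(1-\calL_B/\lambda)_+^\delta,\qquad
 \kappa=\Bigl|\frac12-\frac1p\Bigr|,\qquad
 \delta(p)=\max\Bigl\{n\kappa-\frac12,0\Bigr\}.
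\]
For \(1<p<\infty\), the means \(S_\lambda^\delta f\) converge in \(L^p\) for
every \(f\in L^p\) exactly when
\begin{equation}\label{eq:BR}
 \sup_{\lambda>0}\norm{S_\lambda^\delta}_{L^p(\R^n)\to L^p(\R^n)}<\infty .
\end{equation}
By transplantation \cite{KST}, \eqref{eq:BR} implies the same bound for
\(-\Delta\), so \(\delta>\delta(p)\) is necessary when \(p\ne2\). The
Bochner--Riesz conjecture for special Hermite expansions asserts that, for
\(\calL\), this condition is also sufficient; see \cite{LeeRyu,JLRtwisted}.

After the work of Thangavelu \cite{Thangavelu}, Stempak--Zienkiewicz
\cite{SZ} proved the conjecture in the Stein--Tomas range \(\kappa>1/(n+1)\).
Lee--Ryu \cite{LeeRyu} obtained local estimates in the larger range
\(\kappa>2/(3n+2)\), for the part of the kernel away from its caustic.
Jeong--Lee--Ryu \cite{JLRtwisted} then proved the full conjecture for \(d=1\).
For the Hermite operator, the corresponding conjecture was disproved in
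\cite{LeeRyu} by an example at the turning sphere, where the classical velocity
vanishes. That example has no analogue for \(\calL\), whose orbits have constant
speed, and the conjecture remained open for \(d\ge2\).

\subsection{Main results}
Our first result is a new necessary condition.

\begin{theorem}\label{thm:main}
Let \(n\ge3\), \(B\ne0\), \(1<p<\infty\) and \(\delta\ge0\). If \eqref{eq:BR}
holds, then
\begin{equation}\label{eq:main}
 \delta\ge\frac3{17}\Bigl((n+1)\kappa-\frac12\Bigr).
\end{equation}
\end{theorem}

The right side of \eqref{eq:main} exceeds \(\delta(p)\) precisely when
\[
 \frac1{2n+2}<\kappa<\frac7{14n-3}.
\]
Hence the conjecture is false on \(\C^d\) for every \(d\ge2\). Its analogue also
fails for the Landau Hamiltonian on \(\R^3\), although a proof of the Euclidean
conjecture in \(\R^3\) has been announced \cite{OpenAI}.

In the positive direction, we pass beyond the Stein--Tomas range without any
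localization.

\begin{theorem}\label{thm:positive}
Let \(n=2d\) and \(1<p<\infty\). If \(\kappa\ge2/(3n+2)\) and
\(\delta>\delta(p)\), then \eqref{eq:BR} holds for \(\calL\).
\end{theorem}

For \(d=1\) this recovers \cite{JLRtwisted}. On \(\C^2\), the conjectured index
was known for \(p>10/3\). The two theorems show that it is correct for
\(p\ge14/5\) and wrong for \(5/2<p<106/39\).

The bound \eqref{eq:main} becomes positive at \(p=2(n+1)/n\), which is the
restriction exponent in one dimension higher. This is not an accident. Let
\[
 \mathcal Ef(s,\xi)=\int_{\R^n}e^{i(s|w|^2+\ip\xi w)}f(w)\dd w .
\]
Stein's restriction conjecture for the paraboloid in \(\R^{n+1}\) implies
\begin{equation}\label{eq:restriction}
 \norm{\mathcal Ef}_{L^p(\R^{n+1})}\lesssim\norm f_p,
 \qquad \operatorname{supp}f\subset\{|w|\le1\},
\end{equation}
for all \(p>2(n+1)/n\).

\begin{theorem}\label{thm:threshold}
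Let \(n=2d\). If \eqref{eq:restriction} holds for some finite \(p>2(n+1)/n\),
then \eqref{eq:BR} holds for \(\calL\), this \(p\), and all
\(\delta>(n+1)\kappa-\frac12\). If \(d\ge2\) and \eqref{eq:restriction} holds
for all \(p>2(n+1)/n\), then
\[
 \eqref{eq:BR}\text{ holds for }\calL\text{ and every }\delta>0
 \quad\Longleftrightarrow\quad \kappa\le\frac1{2n+2}.
\]
\end{theorem}

Theorems~\ref{thm:main} and \ref{thm:positive} are unconditional. The last
equivalence is not, and its sufficiency part contains the Euclidean
Bochner--Riesz conjecture in \(\R^n\) for the same \(p\). We do not determine
the exact index for \(1/(2n+2)<\kappa<2/(3n+2)\), and we do not claim that the
constant \(3/17\) is optimal.

The counterexample belongs to a known circle of ideas. Randomized tubes go back
to Fefferman \cite{Fefferman}, and the compression of curved tubes to Bourgain
\cite{Bourgain} and Minicozzi--Sogge \cite{MinicozziSogge}. Our family of orbits
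is modelled on Sogge's example for variably curved \(3\)-manifolds \cite{Sogge}.
Guo--Wang--Zhang \cite{GWZ} showed that a H\"ormander operator violating
Bourgain's condition fails the conjectured bound for some
\(\kappa>1/(2n)\), and Dai--Gong--Guo--Zhang \cite{DGGZ} characterized this
condition for Riemannian distance functions. What is new here is that constant
magnetic fields admit such a compression, together with its quantitative form
\eqref{eq:main}. Theorem~\ref{thm:positive} rests on the estimate of
Guth--Hickman--Iliopoulou \cite{GHI}, as do the local results of \cite{LeeRyu};
the new step is the treatment of the caustic. Theorem~\ref{thm:threshold} adapts
arguments of Carbery \cite{Carbery} and Rogers \cite{Rogers}.

\subsection{Outline of the proof}
Lemmas~\ref{lem:necessary} and \ref{lem:sufficient} reduce all three theorems
to time averages of \(e^{it(\lambda-\calL_B)}\). After rescaling, their kernels
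are carried by the unit speed magnetic orbits.

Fix a circular orbit. Nearby orbits oscillate about it with frequency \(1\) in
the plane of the circle, and with frequency at most \(1/2\) in the other
directions. A displacement that mixes two such directions produces orbits which
follow one hypersurface up to third order and separate later.
Lemma~\ref{lem:compression} makes this quantitative. Placing a wave packet with
a random sign on each orbit gives Proposition~\ref{prop:lower}.

For \(\calL\), the rescaled kernel is a radial function of \(z-w\) times a
magnetic phase, and the radial function has a turning point at \(|z-w|=2\). At
distance \(\mu\) from it we work on balls of radius \(\mu\), where the phase is
a small perturbation of that of the spherical extension operator. Summing over
the balls directly would lose a power of \(\mu\). We first remove the high
angular frequencies of the input, and then sum by orthogonality for twisted
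spherical means. This gives Proposition~\ref{prop:turning}.

\subsection{Organization of the paper}
The two known estimates we use are stated in Section~\ref{sec:known}, and the
reduction to time averages is in Section~\ref{sec:time}.
Sections~\ref{sec:orbits} and \ref{sec:lower} construct the counterexample.
Sections~\ref{sec:radial} and \ref{sec:turning} estimate the kernel away from
and near the turning sphere. Section~\ref{sec:restriction} uses
\eqref{eq:restriction}, and Section~\ref{sec:proofs} completes the proofs.

\subsection{Notation}
We write \(X\lesssim Y\) for \(X\le CY\) with \(C\) independent of \(\lambda\)
and of all dyadic parameters, and \(X\approx Y\) when the reverse inequality
holds as well. The real inner product is \(\ip\cdot\cdot\), and \(\Sph\) is the
unit sphere of \(\R^n\) with its probability measure \(\dd e\). We put
\(h=1/\lambda\). Since \(S_\lambda^\delta\) is self-adjoint, we assume
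\(p\ge2\).

\section{Oscillatory integral and Laguerre estimates}\label{sec:known}

In this section \(n=2d\). The results are needed only for
Theorem~\ref{thm:positive}.

\begin{proposition}[Guth--Hickman--Iliopoulou]\label{prop:GHI}
There is \(c_0>0\) with the following property. On
\(\{|x|\le2\}\times\Sph\), let \(b\) be smooth and let
\[
 \Psi(x,e)=\ip x{\omega e}+\Psi_1(x,e),\qquad
 \omega\in\C,\quad \tfrac12\le|\omega|\le2,
\]
where \(\Psi_1\) is real and smooth with \(\norm{\Psi_1}_{C^3}\le c_0\). If
\(p\ge2(3n+2)/(3n-2)\), \(\varepsilon>0\) and \(\Lambda>0\), then
\[
 \Bigl\|\int_\Sph e^{i\Lambda\Psi(x,e)}b(x,e)F(e)\dd e\Bigr\|_{L^p(|x|\le1)}
 \le C\max\{1,\Lambda\}^{-n/p+\varepsilon}\norm F_{L^p(\Sph)}.
\]
The constant is uniform when \(\Psi_1\) and \(b\) stay in bounded subsets of
\(C^\infty\).
\end{proposition}

This is \cite[Theorem~1.2]{GHI} in local coordinates on \(\Sph\). Indeed,
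\(e\mapsto\nabla_x\Psi(x,e)\) parametrizes a \(C^2\)-small perturbation of a
round sphere, so the phase is positive definite. The proof in \cite{GHI} passes
to a normalized class of phases and amplitudes on which the constant is uniform
\cite[Section~4]{GHI}, and this gives the last assertion.

For \(0<h\le1\), define the magnetic translations and the twisted spherical
means by
\[
 U_zf(w)=e^{-i\ip z{iw}/2h}f(z+w),\qquad
 \mathcal M_Rf(z)=\int_\Sph U_zf(Re)\dd e .
\]

\begin{lemma}[Twisted spherical means]\label{lem:means}
For every interval \(I\subset[1,3]\),
\[
 \int_I\norm{\mathcal M_Rf}_2^2\dd R\lesssim h^{n-1}|I|^{1/2}\norm f_2^2 .
\]
\end{lemma}

\begin{proof}
Put \(X=R^2/2h\) and \(\nu=4k+2d\). By \cite[Theorem~2.4.4]{Thangavelu},
\(\mathcal M_R\) is conjugate, by a dilation independent of \(R\), to
\(\sum_km_k(R)\Pi_k\), where
\[
 m_k(R)=L_k^{d-1}(X)e^{-X/2}/L_k^{d-1}(0).
\]
Thus \(|m_k(R)|\approx(\nu X)^{-(d-1)/2}|\ell_k(X)|\), where \(\ell_k\) is the
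\(L^2\)-normalized Laguerre function of type \(d-1\). Here
\(X\ge1/2\ge1/\nu\), and \cite[Lemma~1.5.3]{Thangavelu} gives
\[
 |\ell_k(X)|\lesssim X^{-1/4}|\nu-X|^{-1/4}\quad(X\le3\nu/2),\qquad
 |\ell_k(X)|\lesssim e^{-cX}\quad(X\ge3\nu/2).
\]
In both cases \(|m_k(R)|^2\lesssim h^{n-1}|2h\nu-R^2|^{-1/2}\). The integral of
this over \(I\) is \(O(h^{n-1}|I|^{1/2})\), uniformly in \(k\). The lemma
follows from the orthogonality of the \(\Pi_k\).
\end{proof}

\section{Decomposition in time}\label{sec:time}

After a dilation we may assume that \(B\) has operator norm one. Put
\(|B|=(-B^2)^{1/2}\). For \(\lambda\ge1\), let \(\calT[\eta]\) be the operator
\[
 \int\eta(t)e^{it(\lambda-\calL_B)}\dd t
\]
conjugated by the dilation \(f\mapsto f(\sqrt\lambda\,\cdot)\). This does not
change its norm on \(L^p\). The propagator is a tensor product of planar
magnetic propagators and free ones. By Mehler's formula, for
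\(\eta\in C_c^\infty((0,\pi))\) the kernel of \(\calT[\eta]\) is
\begin{equation}\label{eq:mehler}
 \begin{gathered}
 K(z,w)=(4\pi ih)^{-n/2}\int\eta(t)
 \det\Bigl(\frac{|B|}{\sin t|B|}\Bigr)^{1/2}e^{i\Phi(t,z,w)/h}\dd t,\\
 \Phi=t+\tfrac14\bigl\langle|B|\cot(t|B|)(z-w),z-w\bigr\rangle
 -\tfrac12\ip z{Bw}.
 \end{gathered}
\end{equation}
For \(\calL\), and \(\eta\) supported in \(0<|t|<\pi\), this reads
\(\calT[\eta]=T_k\), where
\begin{equation}\label{eq:radial}
 \begin{gathered}
 T_kf(z)=\int k(|z-w|)e^{-i\ip z{iw}/2h}f(w)\dd w,\\
 k(r)=(4\pi ih)^{-d}\int\eta(t)(\sin t)^{-d}e^{i(t+\frac14r^2\cot t)/h}\dd t .
 \end{gathered}
\end{equation}

\begin{lemma}\label{lem:necessary}
If \eqref{eq:BR} holds, then \(\norm{\calT[\eta]}_{p\to p}\lesssim h^{-\delta}\)
for each \(\eta\in C_c^\infty((0,\pi))\).
\end{lemma}

\begin{proof}
Define the Schwartz function
\(G(s)=\Gamma(\delta+1)^{-1}\int\eta(t)(it)^{\delta+1}e^{-its}\dd t\). Away from
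\(t=0\), the Fourier transform of \(s_+^\delta\) is
\(\Gamma(\delta+1)(it)^{-\delta-1}\). Hence
\[
 \int\eta(t)e^{it(\lambda-\calL_B)}\dd t
 =\int_0^\infty G(s-\lambda)s^\delta S_s^\delta\dd s ,
\]
and the norm of the right side is \(O(\lambda^\delta)\).
\end{proof}

Let \(\sigma\in[h,1]\) be a power of two. We call \(\eta\)
\emph{\(\sigma\)-adapted} if it is supported in \(\sigma/2\le|t|\le2\sigma\)
and \(|\eta^{(j)}|\le C_j\sigma^{-j}\) for all \(j\).

\begin{lemma}\label{lem:sufficient}
Let \(\beta\ge0\). Suppose that, for the twisted Laplacian,
\begin{equation}\label{eq:dyadic}
 \norm{\calT[\eta]}_{p\to p}\lesssim\sigma(\sigma/h)^\beta
\end{equation}
uniformly over all \(h\), \(\sigma\) and \(\sigma\)-adapted \(\eta\). Then
\eqref{eq:BR} holds for \(\delta>\beta\).
\end{lemma}

\begin{proof}
The means of order \(d\) are uniformly bounded on \(L^p\)
\cite[Section~2.5]{Thangavelu}. Since
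\[
 F(h\calL)=\frac{(-1)^{d+1}}{d!}\int_0^\infty F^{(d+1)}(s)s^dS^d_{s/h}\dd s,
\]
the operators \(F(h\calL)\) are uniformly bounded for \(F\) in a bounded set of
Schwartz functions. We claim that, for \(\psi\in C_c^\infty(\R)\),
\begin{equation}\label{eq:window}
 \norm{\psi(\tau(\lambda-\calL))}_{p\to p}\lesssim(\tau/h)^\beta,
 \qquad h\le\tau\le1 .
\end{equation}
Choose \(\chi\in C_c^\infty((-2,2))\) with \(\sum_l\chi(t+l\pi)=1\). Since
\(e^{-i\pi\calL}=(-1)^d\), Fourier inversion shows that the operator in
\eqref{eq:window} is \(\int\eta(t)e^{it(\lambda-\calL)}\dd t\) with
\[
 \eta(t)=\frac{\chi(t)}{2\pi\tau}\sum_{l\in\mathbb Z}
 \widehat\psi\Bigl(\frac{t+l\pi}\tau\Bigr)e^{il\pi(\lambda-d)} .
\]
For all \(j\) and \(M\),
\(|\eta^{(j)}(t)|\lesssim\tau^{-1-j}(1+|t|/\tau)^{-M}\). Decompose \(\eta\)
dyadically in \(|t|\). The piece \(|t|\lesssim h\) gives \((h/\tau)F(h\calL)\)
with \(F\) as above. The piece \(|t|\approx\sigma\) is
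\(\tau^{-1}(1+\sigma/\tau)^{-M}\) times a \(\sigma\)-adapted function. Summing
\eqref{eq:dyadic} over \(\sigma\) proves \eqref{eq:window}.

We may assume \(\lambda\ge1\), since otherwise \(S_\lambda^\delta=0\). Write
\[
 S_\lambda^\delta=F_0(h\calL)+\sum_{j\ge1}2^{-j\delta}
 \psi\bigl(2^jh(\lambda-\calL)\bigr),
\]
with \(F_0\in C_c^\infty(\R)\) and \(\psi\in C_c^\infty((1/2,2))\). If
\(2^j\le\lambda\), the \(j\)-th term has norm \(O(2^{j(\beta-\delta)})\). If
\(2^j>\lambda\), it is either zero or \(O(2^{-j\delta})\Pi_k\) with
\(|2k+d-\lambda|<2\). By \eqref{eq:window} with \(\tau=1\), applied at the
eigenvalue \(2k+d\), we have \(\norm{\Pi_k}_{p\to p}\lesssim\lambda^\beta\). So
the same bound holds, and the series converges.
\end{proof}

\section{Compression of orbits}\label{sec:orbits}

In this section and the next, \(n\ge3\). An \emph{orbit} is a curve with
\(\ddot\gamma=B\dot\gamma\) and \(|\dot\gamma|=1\). Choose orthonormal
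coordinates in which \(\R^n=\C\oplus\R^{n-2}\) and \(B=i\oplus B_1\), where
\(B_1\) is block diagonal with antisymmetric \(2\times2\) blocks and zeros. Then
\(\gamma_0(s)=(e^{is},0)\) is an orbit.

\begin{lemma}[Compression]\label{lem:compression}
For small \(\rho>0\) there are \(N\approx\rho^{-3n}\) orbits \(\gamma_j\),
within \(O(\rho)\) of \(\gamma_0\) for \(|s|\le2\), with the following
properties.
\begin{enumerate}
\item[(i)] The arcs \(\gamma_j([-2,-1])\) have mutual distances
\(\gtrsim\rho^7\).
\item[(ii)] The \(\rho^{10}\)-neighborhoods of the arcs
\(\gamma_j([-\rho^3,\rho^3])\) all lie in a set \(Y\) with
\(|Y|\lesssim\rho^{7n-4}\).
\end{enumerate}
\end{lemma}

\begin{proof}
Near \(\gamma_0\), use the coordinates \((\tau,q)\), \(|\tau|<3\),
\(q\in\R^{n-1}\), given by
\[
 z=\bigl((1+q_1)e^{i\tau},\ e^{\tau B_1/2}(q_2,\dots,q_{n-1})\bigr).
\]
An orbit close to \(\gamma_0\) is a graph \(q=q(\tau)\), determined by \(q(0)\)
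and \(q'(0)\). Translation in \(\tau\) is a rotation commuting with \(B\), so
these graphs are the solutions of a smooth autonomous system
\[
 q''=G(q,q'),\qquad G(0,0)=0 .
\]
We need two facts about \(G\).

First, the component \(z_1\) of an orbit is \(\zeta+ve^{is}\), where \(|v|=1\)
up to second order in the perturbation. Thus, to first order,
\(q_1=\operatorname{Re}(\zeta e^{-i\tau})\) and \(q_1''=-q_1\). For
\(\tilde q=(q_2,\dots,q_{n-1})\), substitution into
\(\ddot\gamma=B\dot\gamma\) gives \(\tilde q''=\frac14B_1^2\tilde q\) to first
order. Hence
\begin{equation}\label{eq:linear}
 G_j(q,q')=-\beta_j^2q_j+O(|q|^2+|q'|^2),\qquad
 \beta_1=1,\quad 0\le\beta_j\le\tfrac12\ \ (j\ge2).
\end{equation}

Second, let \(J\) be the reflection that changes the sign of the second
coordinate in each \(2\times2\) block of \(B\). Then \(JB=-BJ\), so
\(J\gamma(-s)\) is an orbit whenever \(\gamma(s)\) is. In our coordinates \(J\)
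reverses \(\tau\) and fixes \(q_1\) and \(q_2\). Therefore, with
\(\mathbf e=(1,1,0,\dots,0)\), the functions \(G_1(0,b\mathbf e)\) and
\(G_2(0,b\mathbf e)\) are even in \(b\). So there is \(m\in\R\) with
\begin{equation}\label{eq:even}
 (G_1-G_2)(0,b\mathbf e)=mb^2+O(b^4).
\end{equation}

Put \(H(q)=q_1-q_2-\frac m2q_2^2\). For \(a,b\in\R\) and \(c\in\R^{n-3}\), take
the orbit with
\[
 q(0)=\bigl(a+\tfrac m2a^2,\ a,\ 0\bigr),\qquad q'(0)=(b+mab,\ b,\ c),
\]
parametrized so that \(s=0\) at \(\tau=0\). It is tangent to the hypersurface
\(\{H=0\}\) at \(\tau=0\). Let \((a,b,c)\) run through the points of
\(\rho^7\mathbb Z^{n-1}\) with
\[
 |a|\le\rho^4,\qquad |b|\le\rho,\qquad |c|\le\rho^4 .
\]
Their number is \(\approx\rho^{4+1+4(n-3)-7(n-1)}=\rho^{-3n}\). Along these
orbits \(\dd\tau/\dd s=1+O(\rho)\).

To prove (i), we differentiate in \((a,b,c)\) at the origin. Let
\(s_j(\tau)=\beta_j^{-1}\sin\beta_j\tau\), with \(s_j(\tau)=\tau\) if
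\(\beta_j=0\). By \eqref{eq:linear}, the linearized solutions are
\[
 q_1=a\cos\tau+b\sin\tau,\qquad q_2=a\cos\beta_2\tau+bs_2(\tau),\qquad
 q_j=c_{j-2}s_j(\tau)\ \ (j\ge3).
\]
The Jacobian determinant is \(W(\tau)\prod_{j\ge3}s_j(\tau)\), where
\(W=s_2\cos\tau-\cos\beta_2\tau\sin\tau\). Now \(W(0)=0\) and
\[
 W'(\tau)=-(1-\beta_2^2)s_2(\tau)\sin\tau<0,\qquad 0<|\tau|<\pi .
\]
So the determinant does not vanish for \(-\frac52\le\tau\le-\frac12\). For these
\(\tau\), the map \((a,b,c)\mapsto q(\tau)\) is uniformly bi-Lipschitz near the
origin. Distinct graphs are therefore \(\gtrsim\rho^7\) apart, which proves (i).

To prove (ii), let \(|\tau|\le2\rho^3\). By \eqref{eq:linear} and a continuity
argument,
\[
 |q|\lesssim\rho^4,\qquad |q''|\lesssim\rho^2,\qquad
 q'=b\mathbf e+O(\rho^4).
\]
In particular \(|q_j|\lesssim\rho^7\) for \(j\ge3\), and
\(G(q,q')=G(0,b\mathbf e)+O(\rho^4)\). By \eqref{eq:even},
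\[
 \frac{\dd^2}{\dd\tau^2}H(q)
 =(G_1-G_2)(q,q')-m(q_2')^2-mq_2q_2''=O(\rho^4).
\]
Since \(H(q)\) and its derivative vanish at \(\tau=0\), we get
\(|H(q)|\lesssim\rho^{10}\). Thus (ii) holds with
\[
 Y=\bigl\{|\tau|\le C\rho^3,\ |q_2|\le C\rho^4,\ |H(q)|\le C\rho^{10},\
 |q_j|\le C\rho^7\ (j\ge3)\bigr\},
\]
whose measure is \(\approx\rho^{17+7(n-3)}=\rho^{7n-4}\).
\end{proof}

\section{The lower bound}\label{sec:lower}

We now attach a wave packet to each orbit of Lemma~\ref{lem:compression}. Fix
\(\eta\in C_c^\infty((0,\pi/2))\) with \(\eta=1\) on \([1/4,5/4]\), and put
\[
 v(t,z,w)=\frac{|B|}{2\sin t|B|}e^{tB}(z-w)
 =\tfrac12\bigl(|B|\cot t|B|+B\bigr)(z-w).
\]
The phase in \eqref{eq:mehler} satisfies
\[
 \partial_t\Phi=1-|v|^2,\qquad \nabla_z\Phi=v-\tfrac12Bz .
\]
For \(z\ne w\), the function \(|v|^2\) has negative derivative on
\(0<t<\pi/2\). So \(\Phi\) has at most one critical point \(t(z,w)\) there, and
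it is nondegenerate. Let \(\mathcal U\) be the open set where
\(t(z,w)\in(1/4,5/4)\). Write \(\phi(z,w)\) and \(v(z,w)\) for the values of
\(\Phi\) and \(v\) at the critical point. On compact subsets of \(\mathcal U\),
stationary phase gives
\begin{equation}\label{eq:kernel}
 K(z,w)=c_nh^{-(n-1)/2}e^{i\phi(z,w)/h}\bigl(a_0(z,w)+O(h)\bigr),
\end{equation}
where \(c_n\ne0\) and \(a_0\) is smooth and positive. Moreover,
\begin{equation}\label{eq:gradient}
 \nabla_z\phi=v(z,w)-\tfrac12Bz,\qquad |v(z,w)|=1 .
\end{equation}
For an orbit \(\gamma\),
\[
 \gamma(s)-\gamma(s-2t)=\int_0^{2t}e^{-uB}\dot\gamma(s)\dd u
 =\frac{2\sin t|B|}{|B|}e^{-tB}\dot\gamma(s).
\]
Hence, if \(\frac12<s-s'<\frac52\), then
\((\gamma(s),\gamma(s'))\in\mathcal U\) and
\begin{equation}\label{eq:velocity}
 v(\gamma(s),\gamma(s'))=\dot\gamma(s).
\end{equation}

Set \(h=\rho^{17}\), and let \(c>0\) be a small fixed constant. Let \(A_j\) be
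the \(c\rho^7\)-neighborhood of \(\gamma_j([-2,-1])\), and let \(Y_j\) be the
\(c\rho^{10}\)-neighborhood of \(\gamma_j([-\rho^3,\rho^3])\). The sets
\(Y_j\times A_j\) lie in a fixed compact subset of \(\mathcal U\).

\begin{lemma}\label{lem:packet}
There are functions \(f_j\) with \(|f_j|=\one_{A_j}\) and
\[
 |\calT[\eta]f_j|\gtrsim\rho^{-3(n-1)/2}\qquad\text{on }Y_j .
\]
\end{lemma}

\begin{proof}
Write \(\gamma=\gamma_j\), \(z_0=\gamma(0)\) and \(w_0=\gamma(-1)\). For
\(z\in Y_j\) and \(w\in A_j\), put
\[
 D=\phi(z,w)-\phi(z,w_0)-\phi(z_0,w)+\phi(z_0,w_0).
\]
By \eqref{eq:gradient}, \(D\) is the integral of the vector field
\(v(\cdot,w)-v(\cdot,w_0)\) along a path from \(z_0\) to \(z\). We follow
\(\gamma\) to a point within \(c\rho^{10}\) of \(z\), and then a straight
segment. By \eqref{eq:velocity}, \(v(\gamma(s),w_0)=\dot\gamma(s)\) and
\(v(\gamma(s),w)=\dot\gamma(s)+O(c\rho^7)\). Both are unit vectors, so on the
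arc the integrand is
\[
 \ip{v(\gamma(s),w)-\dot\gamma(s)}{\dot\gamma(s)}
 =-\tfrac12|v(\gamma(s),w)-\dot\gamma(s)|^2=O(c^2\rho^{14}).
\]
On the segment the integrand is \(O(c\rho^7)\). Therefore
\[
 |D|\lesssim\rho^3\cdot c^2\rho^{14}+c\rho^{10}\cdot c\rho^7=2c^2h .
\]
For small \(c\) we have \(|D|\le h/10\). Take
\(f_j(w)=\one_{A_j}(w)e^{-i\phi(z_0,w)/h}\). By \eqref{eq:kernel},
\[
 |\calT[\eta]f_j(z)|\gtrsim h^{-(n-1)/2}|A_j|
 \approx\rho^{-17(n-1)/2+7(n-1)}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:lower}
For \(2\le p<\infty\) and small \(h\),
\[
 \norm{\calT[\eta]}_{p\to p}\gtrsim h^{-\frac3{17}((n+1)\kappa-\frac12)} .
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:compression}(i), the \(A_j\) are disjoint when \(c\) is small.
Their union \(A\) has measure \(\approx N\rho^{7(n-1)}\approx\rho^{4n-7}\).
Apply \(\calT[\eta]\) to \(\sum_j\pm f_j\) and average over the signs.
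Khintchine's inequality gives
\[
 \Bigl\|\Bigl(\sum_j|\calT[\eta]f_j|^2\Bigr)^{1/2}\Bigr\|_p
 \lesssim\norm{\calT[\eta]}_{p\to p}|A|^{1/p}.
\]
We have \(Y_j\subset Y\) and \(|Y_j|\approx\rho^{3+10(n-1)}\). By H\"older's
inequality on \(Y\) and Lemma~\ref{lem:packet}, the left side is at least a
constant times
\[
 |Y|^{-\kappa}\bigl(N\rho^{-3(n-1)}\rho^{3+10(n-1)}\bigr)^{1/2}
 \approx|Y|^{-\kappa}\bigl(\rho^3|A|\bigr)^{1/2}.
\]
Consequently,
\[
 \norm{\calT[\eta]}_{p\to p}\gtrsim\rho^{3/2}\bigl(|A|/|Y|\bigr)^\kappa
 \gtrsim\rho^{3/2-3(n+1)\kappa}.
\]
Since \(\rho=h^{1/17}\), this is the claim.
\end{proof}

\section{Radial kernel estimates}\label{sec:radial}

We now turn to upper bounds for the twisted Laplacian, so \(n=2d\). This section
decomposes the kernel \eqref{eq:radial} and estimates the part away from the
turning sphere \(|z-w|=2\). A direct computation gives
\begin{equation}\label{eq:covariance}
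 |T_kf(z+\zeta)|=|T_kU_zf(\zeta)| .
\end{equation}
Hence, for every \(\varrho>0\),
\begin{equation}\label{eq:average}
 \norm{T_kf}_p^p\approx\int_{\C^d}\int_{|x|\le1}
 |T_kU_zf(\varrho x)|^p\dd x\dd z .
\end{equation}

\begin{lemma}\label{lem:structure}
Let \(\eta\) be \(\sigma\)-adapted, put \(\Lambda=\sigma/h\), and fix a small
\(\mu_0>0\). Then
\begin{equation}\label{eq:tail}
 \int_{|z|\ge5\sigma}|k(|z|)|\dd z\lesssim\sigma .
\end{equation}
Moreover, up to a kernel whose \(L^1(\C^d)\) norm is \(O(\sigma)\), \(k\) is a
sum of the following terms.
\begin{enumerate}
\item[(a)] There are \(O(1)\) kernels
\[
 \sigma^{1-n}\Lambda^{(n-1)/2}e^{i\Lambda g(r/\sigma)}a(r/\sigma),
\]
where \(a\) is supported in a fixed compact subset of \((0,\infty)\), and
\(g'(R)^2+\sigma^2R^2/4=1\) on \(\operatorname{supp}a\).
\item[(b)] If \(\sigma=1\), then for each dyadic \(\mu\) with
\(h^{2/3}\le\mu\le\mu_0\) there are \(O(1)\) kernels
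\[
 h^{-(n-1)/2}\mu^{-1/4}e^{i\mu^{3/2}\Gamma(u)/h}a(u),\qquad u=\frac{2-r}\mu,
\]
where \(a\) is supported in \([-4,4]\).
\end{enumerate}
The functions \(g\) and \(\Gamma\) are real, and \(g,\Gamma,a\) lie in bounded
subsets of \(C^\infty(\R)\). The bounds for \(\Gamma\) do not depend on
\(\mu_0\).
\end{lemma}

\begin{proof}
With \(t=\sigma s\) and \(r=\sigma R\),
\[
 k(r)=\sigma^{1-n}\Lambda^d\int\tilde\eta(s)e^{i\Lambda\varphi}\dd s,\qquad
 \varphi=s+\tfrac14R^2\sigma\cot\sigma s,
\]
where \(\tilde\eta\) is bounded in \(C^\infty\) and supported in
\(1/2\le|s|\le2\). We have
\[
 \partial_s\varphi=1-\frac{\sigma^2R^2}{4\sin^2\sigma s}.
\]
If \(R\ge5\) or \(R\) is small, then \(|\partial_s\varphi|\gtrsim1+R^2\), and
integration by parts gives \(|k(r)|\lesssim\sigma^{1-n}(1+R)^{-2n}\). This
proves \eqref{eq:tail}.

For the remaining \(R\), the critical points satisfy
\(\sigma R=2|\sin\sigma s|\), and there
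\(|\partial_s^2\varphi|\approx|\cos\sigma s|\). They are uniformly nondegenerate
unless \(\sigma=1\) and \(|r-2|\le\mu_0\). Outside that range, stationary phase
gives the terms (a), since the critical value \(g\) has
\(g'=\frac12R\sigma\cot\sigma s=\pm\cos\sigma s\).

Now let \(\sigma=1\) and \(|r-2|\le\mu_0\). We may assume that \(h\) is small
and, up to a negligible error, that \(t=\pm\pi/2+s\) with \(|s|\le1/4\). Up to a
constant, the phase is then
\[
 \varphi=s-\tfrac14r^2\tan s .
\]
Take a smooth dyadic partition in \(r\) such that \(|u|\le4\) on each piece, and
\(|u|\ge1/4\) except for the smallest \(\mu\). Where \(|s|\ge C\mu^{1/2}\),
\[
 |\partial_s\varphi|\approx s^2,\qquad
 |\partial_s^j\partial_u^l\varphi|\lesssim|s|^{3-j}.
\]
Integration by parts on dyadic intervals in \(s\) shows that this part of \(k\),
with all its \(u\)-derivatives, is
\(O(h^{-d}\mu^{1/2}(h/\mu^{3/2})^M)\). It is of the form (b) with \(\Gamma=0\).
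In the rest put \(s=\mu^{1/2}s'\). Then
\[
 \varphi=\mu^{3/2}\bigl(us'-\tfrac13s'^3+O(\mu)\bigr)
\]
in \(C^\infty\). If \(\mu\approx h^{2/3}\), we obtain (b) with \(\Gamma=0\)
directly. Otherwise there is no critical point for \(u<0\), and there are two
nondegenerate ones for \(u>0\). Stationary phase with the parameter
\(\mu^{3/2}/h\) gives (b), because
\[
 h^{-d}\mu^{1/2}(h/\mu^{3/2})^{1/2}=h^{-(n-1)/2}\mu^{-1/4}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:regular}
Let \(2(3n+2)/(3n-2)\le p<\infty\) and \(\varepsilon>0\). If \(k\) is a kernel
of type \textup{(a)}, then
\(\norm{T_k}_{p\to p}\lesssim\sigma\Lambda^{\delta(p)+\varepsilon}\).
\end{proposition}

\begin{proof}
Use \eqref{eq:average} with \(\varrho=c\sigma\), where \(c\) is small and fixed,
and write \(w=\sigma Re\). Only \(R\) within \(c\) of \(\operatorname{supp}a\)
contributes. The phase of \(T_kU_zf(c\sigma x)\) is
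\[
 \Lambda\bigl[g(|Re-cx|)-\tfrac12c\sigma R\ip x{ie}\bigr]
 =\Lambda g(R)+c\Lambda\bigl[\ip x{\omega e}+\Psi_1(x,e)\bigr],
\]
where \(\omega=-g'(R)-i\sigma R/2\). Here \(|\omega|=1+O(c)\), and
\(\Psi_1=O(c)\) in \(C^\infty\). Proposition~\ref{prop:GHI} and Minkowski's
inequality give
\[
 \norm{T_kU_zf(c\sigma x)}_{L^p(|x|\le1)}
 \lesssim\sigma\Lambda^{(n-1)/2-n/p+\varepsilon}
 \int_{R\approx1}\norm{f(z+\sigma Re)}_{L^p(\Sph)}\dd R .
\]
Take the \(L^p\) norm in \(z\), and note that \((n-1)/2-n/p=\delta(p)\).
\end{proof}

\section{The turning sphere}\label{sec:turning}

This section estimates the kernels of type (b). The argument of
Proposition~\ref{prop:regular}, used on balls of radius \(\mu\), would lose a
power of \(\mu\). The loss is recovered because each ball sees only the low
angular frequencies of the input, and these are almost orthogonal as the ball
varies.

Let \(\psi\in C_c^\infty(\R)\) satisfy \(0\le\psi\le1\), be equal to \(1\) near
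the origin, and have sufficiently small support. For \(L\ge1\), put
\(P_L=\psi(-\Delta_\Sph/L^2)\). As usual for smooth spectral cutoffs on a compact
manifold, these operators are uniformly bounded on \(L^\infty(\Sph)\). Write
\[
 F_{z,R}(e)=U_zf(Re).
\]

\begin{lemma}[Orthogonality]\label{lem:orthogonality}
For every interval \(I\subset[1,3]\) and \(2\le p<\infty\),
\[
 \int_{\C^d}\int_I\norm{P_LF_{z,R}}_{L^p(\Sph)}^p\dd R\dd z
 \lesssim(Lh)^{n-1}|I|^{1/2}\norm f_p^p .
\]
\end{lemma}

\begin{proof}
The linear map \(f\mapsto P_LF_{z,R}(e)\) is bounded on \(L^\infty\). By
interpolation it suffices to treat \(p=2\). We claim that, for \(R\in[1,3]\) and
\(F\in L^2(\Sph)\),
\begin{equation}\label{eq:gaussian}
 \norm{P_LF}_2^2\lesssim L^{n-1}\int_{\R^n}
 \Bigl|\int_\Sph e^{iL\ip\xi{Re}}F(e)\dd e\Bigr|^2e^{-|\xi|^2/2}\dd\xi .
\end{equation}
The right side is a constant multiple of the quadratic form of the zonal kernel
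\(L^{n-1}e^{-L^2R^2|e-e'|^2/2}\), and this form is nonnegative. Its eigenvalue on
spherical harmonics of degree \(l\) is
\[
 L^{n-1}\int_\Sph e^{-L^2R^2|e-e'|^2/2}Z_l(\ip e{e'})\dd e',
\]
where \(Z_l\) is the Gegenbauer polynomial with \(Z_l(1)=1\). Since
\(|Z_l|\le1\), Bernstein's inequality gives
\(Z_l(\cos\vartheta)\ge1-l^2\vartheta^2/2\). The eigenvalue is therefore at least
\(c-Cl^2/L^2\). This proves \eqref{eq:gaussian} when the support of \(\psi\) is
small.

Put \(f_\xi(w)=e^{iL\ip\xi w}f(w)\). Then
\[
 \Bigl|\int_\Sph e^{iL\ip\xi{Re}}F_{z,R}(e)\dd e\Bigr|=|\mathcal M_Rf_\xi(z)| .
\]
Apply \eqref{eq:gaussian} to \(F_{z,R}\), integrate in \(z\) and \(R\), and use
Lemma~\ref{lem:means} for each \(\xi\).
\end{proof}

\begin{proposition}\label{prop:turning}
Let \(2(3n+2)/(3n-2)\le p<\infty\) and \(\varepsilon>0\), and let \(\mu_0\) be
sufficiently small. If \(k\) is a kernel of type \textup{(b)}, then
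\[
 \norm{T_k}_{p\to p}\lesssim\mu^{3\kappa/2}h^{-\delta(p)-\varepsilon}.
\]
\end{proposition}

\begin{proof}
Put \(\Lambda=\mu/h\) and \(I=[2-5\mu,2+5\mu]\). For \(|x|\le1\), polar
coordinates show that \(T_kU_zf(\mu x)\) is a constant multiple of
\[
 h^{-(n-1)/2}\mu^{-1/4}\int_I\int_\Sph
 e^{i\Lambda\Psi_R(x,e)}a(u)F_{z,R}(e)\dd e\,R^{n-1}\dd R ,
\]
where
\[
 u=\frac{2-|Re-\mu x|}\mu,\qquad
 \Psi_R(x,e)=-\tfrac12R\ip x{ie}+\mu^{1/2}\Gamma(u).
\]
For \(R\in I\), the function \(u\) is bounded in
\(C^\infty(\{|x|\le2\}\times\Sph)\). Thus \(\Psi_R\) satisfies the hypotheses of
Proposition~\ref{prop:GHI} when \(\mu_0\) is small.

Let \(\varepsilon_1>0\) be small and put \(L=h^{-\varepsilon_1}\Lambda\). For
every \(M\),
\[
 \bigl\|(1-P_L)\bigl(e^{i\Lambda\Psi_R}a(u)\bigr)\bigr\|_{L^2(\Sph)}
 \lesssim L^{-2M}
 \bigl\|\Delta_\Sph^M\bigl(e^{i\Lambda\Psi_R}a(u)\bigr)\bigr\|_{L^2(\Sph)}
 \lesssim h^{2M\varepsilon_1}.
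\]
Since \(P_L\) is real and symmetric, we may replace \(F_{z,R}\) by
\(P_LF_{z,R}\). By \eqref{eq:average}, the resulting error in
\(\norm{T_kf}_p\) is \(O(h^{M}\norm f_p)\) for every \(M\).

For the main term, apply Proposition~\ref{prop:GHI} for each \(z\) and \(R\), and
then H\"older's inequality in \(R\). By \eqref{eq:average} with \(\varrho=\mu\),
its \(L^p\) norm is at most a constant times
\[
 h^{-(n-1)/2}\mu^{-1/4}\Lambda^{-n/p+\varepsilon_1}\mu^{1-1/p}
 \Bigl(\int_{\C^d}\int_I\norm{P_LF_{z,R}}_p^p\dd R\dd z\Bigr)^{1/p}.
\]
By Lemma~\ref{lem:orthogonality}, the last factor is
\(O(h^{-n\varepsilon_1}\mu^{(n-1/2)/p}\norm f_p)\). The total exponent of
\(\mu\) is
\[
 -\frac14-\frac np+1-\frac1p+\frac{n-1/2}p=\frac{3\kappa}2 ,
\]
and that of \(h\) is \(-\delta(p)-O(\varepsilon_1)\).
\end{proof}

\section{The restriction estimate}\label{sec:restriction}

The next bound keeps the time variable instead of integrating it out by
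stationary phase. The turning sphere then plays no role.

\begin{proposition}\label{prop:restriction}
If \eqref{eq:restriction} holds for a finite \(p>2(n+1)/n\), then
\eqref{eq:dyadic} holds with \(\beta=(n+1)\kappa-\frac12\).
\end{proposition}

\begin{proof}
Decompose \(f\) into pieces supported in cubes of diameter \(\sigma\). By
\eqref{eq:tail}, it suffices to estimate a single piece. By
\eqref{eq:covariance}, we may assume that it is supported in
\(\{|w|\le\sigma\}\). Parabolic rescaling of \eqref{eq:restriction} gives
\[
 \norm{\mathcal Ef}_{L^p(\R^{n+1})}\lesssim\sigma^{n-(2n+2)/p}\norm f_p .
\]
We have
\[
 \tfrac14|z-w|^2\cot t-\tfrac12\ip z{iw}
 =\tfrac14(|z|^2+|w|^2)\cot t-\frac{\ip{e^{-it}z}w}{2\sin t}.
\]
Hence \eqref{eq:radial} yields
\[
 |\calT[\eta]f(z)|\lesssim(h\sigma)^{-n/2}\int_{\sigma/2\le|t|\le2\sigma}
 \Bigl|\mathcal Ef\Bigl(\frac{\cot t}{4h},
 -\frac{e^{-it}z}{2h\sin t}\Bigr)\Bigr|\dd t .
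\]
For each sign of \(t\), the map from \((t,z)\) to the argument of
\(\mathcal Ef\) is injective, with Jacobian
\(\approx(h\sigma^2)^{-1}(h\sigma)^{-n}\). By H\"older's inequality in \(t\),
\[
 \begin{aligned}
 \norm{\calT[\eta]f}_p
 &\lesssim(h\sigma)^{-n/2}\sigma^{1-1/p}(h^{n+1}\sigma^{n+2})^{1/p}
 \sigma^{n-(2n+2)/p}\norm f_p\\
 &=\sigma(\sigma/h)^{n/2-(n+1)/p}\norm f_p .
 \end{aligned}
\]
The last exponent equals \((n+1)\kappa-\frac12\).
\end{proof}

\section{Proofs of Theorems~\ref{thm:main}, \ref{thm:positive} and
\ref{thm:threshold}}\label{sec:proofs}

Suppose that \eqref{eq:BR} holds, with \(n\ge3\) and \(B\ne0\).
Lemma~\ref{lem:necessary} and Proposition~\ref{prop:lower} give
\[
 h^{-\frac3{17}((n+1)\kappa-\frac12)}\lesssim h^{-\delta}
\]
for all small \(h\). This proves Theorem~\ref{thm:main}.

For \(p\ge2\), the condition \(\kappa\ge2/(3n+2)\) means
\(p\ge2(3n+2)/(3n-2)\). Decompose the kernel by Lemma~\ref{lem:structure}, and
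apply Propositions~\ref{prop:regular} and \ref{prop:turning}. The factors
\(\mu^{3\kappa/2}\) are summable, so \eqref{eq:dyadic} holds with
\(\beta=\delta(p)+\varepsilon\) for every \(\varepsilon>0\).
Theorem~\ref{thm:positive} follows from Lemma~\ref{lem:sufficient}.

The first assertion of Theorem~\ref{thm:threshold} follows from
Proposition~\ref{prop:restriction} and Lemma~\ref{lem:sufficient}. Assume now
that \eqref{eq:restriction} holds for all \(p>2(n+1)/n\). The exponent
\((n+1)\kappa-\frac12\) tends to zero as \(p\) decreases to \(2(n+1)/n\).
Interpolation with the trivial bound
\(\norm{\calT[\eta]}_{2\to2}\lesssim\sigma\) gives \eqref{eq:dyadic} for every
\(\beta>0\) and \(2\le p\le2(n+1)/n\). Thus \eqref{eq:BR} holds for all
\(\delta>0\) when \(\kappa\le1/(2n+2)\). For larger \(\kappa\) and \(d\ge2\),
Theorem~\ref{thm:main} shows that it fails for small \(\delta>0\).\qed

\end{document}
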